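\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\e}{\epsilon}

\title[Global existence]{Existence of Poincar\'e-Einstein fillings for almost maximal Yamabe constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed conformal manifold of dimension $n\geq 7$ is the conformal infinity of a complete conformally compact Einstein manifold, provided that its Yamabe constant is close to that of the round sphere. The required closeness depends only on $n$. Nothing is assumed about topology or curvature.
\end{abstract}

\maketitle

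\section{Introduction}

Let $\overline X$ be a compact manifold of dimension $n+1$ with interior $X$ and boundary $M$. A metric $g_+$ on $X$ is {\em conformally compact} if $r^2g_+$ extends to a metric on $\overline X$, where $r$ is a defining function for $M$. The conformal class induced on $M$ is its {\em conformal infinity}. If also
\[ \Ric(g_+)=-ng_+, \]
then $(X,g_+)$ is a {\em Poincar\'e-Einstein} manifold, and we call it a filling of its conformal infinity. The basic problem in the subject is to decide which conformal classes have a filling.

Near infinity there is no obstruction. Fefferman-Graham \cite{FG} solved the equation formally, and Gursky-Sz\'ekelyhidi \cite{GS} showed that every smooth conformal class is the conformal infinity of an Einstein metric on a thin collar $M\times(0,1]$. Much less is known about complete metrics. Graham-Lee \cite{GL} filled in small perturbations of the round sphere, Lee \cite{Lee} perturbed more general nondegenerate fillings, and Mazzeo-Pacard \cite{MP} glued fillings together. When $n=3$, the degree theory of Anderson \cite{An} and the compactness results of Chang-Ge \cite{CG}, Loren \cite{Lo} and Mazurowski-Wang-Yao-Zhou \cite{MWYZ} produce fillings of positive conformal classes on $\Sp^3$. That approach uses the special structure of Einstein four-manifolds, and the connectedness of the space of positive scalar curvature metrics. In higher dimensions positivity is not enough: Gursky-Han \cite{GH} found positive classes on $\Sp^7$ with no filling on the ball. To our knowledge, the fillings known for $n\geq4$ all come from an explicit or symmetric ansatz, possibly followed by perturbation or gluing.

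In this paper we prove global existence under a single conformally invariant inequality. Let $p=\frac{2n}{n-2}$, and recall the Yamabe constant
\[ Y(M,[g_M])=\inf_{u\neq0}\ \|u\|_{L^p}^{-2}\int_M \frac{4(n-1)}{n-2}|\nabla u|^2+R_{g_M}u^2 . \]
By Aubin \cite{Au} it is at most $Y(\Sp^n)=n(n-1)\omega_n^{2/n}$, where $\omega_n$ is the volume of the unit sphere.

\begin{thm}\label{thm:main}
For each $n\geq7$ there are $\delta_n,C_n>0$ with the following property. Let $(M,g_M)$ be a smooth, connected, closed $n$-manifold such that
\begin{equation}\label{eq:Y}
Y(M,[g_M])\geq(1-\delta)Y(\Sp^n)
\end{equation}
for some $0<\delta\leq\delta_n$. Then there is a Poincar\'e-Einstein manifold $(X,g_+)$ satisfying:

\noindent $(i)$ $g_+$ has a $C^{3}$ compactification, and its conformal infinity is $(M,[g_M])$.

\noindent $(ii)$ The sectional curvatures of $g_+$ differ from $-1$ by at most $C_n\delta^{1/3}$.

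\noindent $(iii)$ If $M=\Sp^n$, or more generally if $\pi_1(M)$ is finite, then $\overline X$ is diffeomorphic to the closed ball.
\end{thm}

The closest earlier result is due to Li-Qing-Shi \cite{LQS}, building on Dutta-Javaheri \cite{DJ}. They showed that under \eqref{eq:Y} a filling, if there is one, has curvature close to $-1$. The new assertion in Theorem~\ref{thm:main} is that a filling exists.

Condition \eqref{eq:Y} does not place $[g_M]$ near a model. It holds for classes on $\Sp^n$ whose Weyl tensor is arbitrarily large in $L^{n/2}$ (see \cite{ABKS}), and for classes on connected sums of arbitrarily many copies of $\Sp^1\times\Sp^{n-1}$ (see \cite{Ko}). We do not even assume that $M$ is a boundary. The manifold $X$ is constructed along with the metric.

The idea is to keep the conformal infinity fixed, and to make the collar thicker until it closes up. Suppose that the equation has been solved on a collar, and let $q$ be a point lying at distance $D$ beyond its inner edge. As in \cite{DJ,LQS}, the distance from $q$ gives a test function for the Yamabe quotient. We have to truncate this function, at a cost which is exponentially small in $D$. Then \eqref{eq:Y} forces the Weyl tensor at $q$ to be $O(e^{-2.05D}+\delta^{1/3})$. The Weyl tensor of the conformal infinity appears at order $e^{-2D}$, so in the limit $\delta\to0$ the collar should be asymptotic to a hyperbolic manifold. We prove this, and we show that the hyperbolic manifold is a domain in $\HH^{n+1}$. The rest of $\HH^{n+1}$ then supplies the material for a thicker collar, whose topology may be different. Positive scalar curvature makes the process stop after finitely many steps.

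The truncation is where we need $n\geq7$. At best it costs $e^{-(n-2)D}$, and this must be smaller than $(e^{-2D})^2$. The same comparison occurs in Aubin's argument \cite{Au}, for which $n=6$ is the borderline case. We do not treat $4\leq n\leq6$.

In the next section we introduce collars and the gauge-fixed equation, and we deduce Theorem~\ref{thm:main} from an extension theorem for collars. The remaining sections prove the extension theorem.

\section{The nonlinear problem}\label{sec:nonlinear}

We fix a representative $g_M$ with positive scalar curvature. Unless we say otherwise, constants $C$ depend only on $n$, and subscripts indicate further dependence. We will use the exponents
\[ \theta=3.1,\qquad N=3.2 . \]
For a metric $g$ in dimension $n+1$ we write $E=\Ric(g)+ng$. We write $F$ for the curvature tensor of $g$ minus the tensor of constant curvature $-1$.

If $P$ is the Schouten tensor of $g_M$, then by \cite{FG} the metric
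\[ g_0=r^{-2}(dr^2+g_M-r^2P) \]
has $F=O(r^2)$ and $E=O(r^4)$, together with all covariant derivatives. Let $\overline X$ be a connected, possibly noncompact, manifold with boundary $M$. Let $g$ be a smooth metric on its interior $X$ such that, in a product neighborhood of $M$,
\begin{equation}\label{eq:asymp}
|\nabla^j(g-g_0)|=O(r^\theta)\quad\text{for all }j.
\end{equation}
No uniformity is required in \eqref{eq:asymp}. The metric $\bar g=r^2g$ is then $C^3$ up to $M$.

Given $\varphi\in C^\infty(M)$, extend $\varphi$ by solving
\[ 2\langle dr,d\varphi\rangle_{\bar g}+r|d\varphi|^2_{\bar g}=r^{-1}(1-|dr|_{\bar g}^2). \]
This equation is noncharacteristic with $C^2$ coefficients, so the solution is $C^2$ up to $M$. Near $M$ the function $b_\varphi=\log r+\varphi$ satisfies $|\nabla b_\varphi|_g=1$. Since $\partial_r\varphi=0$ and $\partial_r^2\varphi=-\frac12|d\varphi|^2$ along $M$, a direct calculation gives
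\begin{equation}\label{eq:bphi}
\nabla^2b_\varphi=-(g-db_\varphi^2)+O(r),\qquad
\Delta b_\varphi=-n-\frac{R_{e^{2\varphi}g_M}}{2(n-1)}e^{2b_\varphi}+o(r^2).
\end{equation}

For very negative $s$, define the {\em depth function} $b$ to be $b_0$ on $\{b_0\leq s\}$, and $s+d(\cdot,\{b_0\leq s\})$ elsewhere. It is $1$-Lipschitz and independent of $s$. We call $(X,g)$ a {\em collar of depth $T$} if $b<T$ on $X$, and $M\cup\{b\leq s\}$ is compact for all $s<T$. A collar need not be a product, and $\overline X$ may be compact.

In a collar, closed balls about $q$ of radius less than $T-b(q)$ are compact. Every point is the origin of a {\em descending ray}, meaning a geodesic ray along which $b$ decreases at unit rate. Scaling $g_M$ adds the same constant to $b$ and $T$, so we can always normalize $T=0$.

The following is a version of the Riccati argument of Witten-Yau \cite{WY} and Cai-Galloway \cite{CaG}.

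\begin{lem}\label{lem:riccati}
Suppose that a collar of depth $T$ satisfies $|E|\leq\e e^{s(b-T)}$, where $s\geq3$. Then in the barrier sense, and so also in the viscosity and distributional senses,
\[ \Delta b\leq-n+\e e^{s(b-T)} . \]
If $\e\leq1$, then $b\leq T_0$ for a constant $T_0$ depending only on $g_M$.
\end{lem}
\begin{proof}
Parametrize a descending ray by $b$, and let $-n+z$ be the mean curvature of the level sets along it. The Riccati equation gives $z'-2z+z^2/n\leq|E|$. By \eqref{eq:bphi}, $e^{-2b}z\to-R_{g_M}/2(n-1)$ as $b\to-\infty$. Integrating,
\[ z\leq-\frac{\min R_{g_M}}{2(n-1)}e^{2b}+\e e^{s(b-T)} . \]
Calabi's barrier argument gives the first claim. If $\e\leq1$, then $z\leq-100n$ once $b$ exceeds a constant depending on $g_M$. The Riccati inequality then produces a focal point within unit distance, which bounds $b$.
\end{proof}

We say that a collar of depth $T$ is {\em $\e$-admissible} if
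\[ |F|+|\nabla F|+|\nabla^2F|\leq\e,\qquad |E|+|\nabla E|\leq\e e^{\theta(b-T)} . \]
We say that it is {\em regular} if
\begin{equation}\label{eq:regular}
|F|\leq\tfrac1{10},\qquad|\nabla^jF|\leq C_j,\qquad|\nabla^jE|\leq C_je^{n(b-T)}\quad\text{for all }j,
\end{equation}
where the $C_j$ are the dimensional constants produced by the next proof.

We use the Bianchi gauge, as in \cite{GL,GS}. In contrast with \cite{GS} we do not impose the gauge condition on the inner boundary. The resulting metric is not exactly Einstein, but the estimates are uniform and the error decays quickly.

\begin{prop}\label{prop:correct}
There is $\e_0=\e_0(n)\in(0,1)$ such that if $(M,g_M)$ has an $\e_0$-admissible collar $(X,g)$ of depth $T$, then it has a regular collar of depth $T-7$. If $b\leq T-10$ on $X$, then the new collar is a Poincar\'e-Einstein metric on $X$.
\end{prop}
\begin{proof}
Let $T=0$. With $\mathcal B_gh=-\mathrm{div}\,h+\frac12d\,\tr h$, consider
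\[ \mathcal N(h)=\Ric(g+h)+n(g+h)+\delta^*_{g+h}\mathcal B_gh=E+\tfrac12\mathcal Lh+\mathcal Q(h), \]
where $\mathcal Lh=\nabla^*\nabla h-2h+2(\tr h)g$. We use H\"older norms weighted by $e^{-\theta b}$. They are computed on balls of radius $\frac12$ centered in $\{b\leq-3\}$, after pulling back by the exponential map. The linear part of $\mathcal Q$ is a contraction with $F$. So for small $h_1,h_2$,
\[ \|\mathcal Q(h_1)-\mathcal Q(h_2)\|_{0,\alpha}\leq C(\e_0+\|h_1\|_{2,\alpha}+\|h_2\|_{2,\alpha})\|h_1-h_2\|_{2,\alpha}. \]

Kato's inequality gives $(\Delta+2)|h|\geq-|\mathcal Lh|$, while Lemma~\ref{lem:riccati} gives $(\Delta+2)e^{\theta b}\leq-e^{\theta b}$. By the maximum principle, the Dirichlet problem for $\mathcal Lh=f$ on a smooth compact domain is uniquely solvable, with $\sup e^{-\theta b}|h|\leq\sup e^{-\theta b}|f|$. Exhaust $\{b<-1\}$ by such domains, and take limits along a fixed ultrafilter. By the Schauder estimates this gives a bounded right inverse $\mathcal R$ of $\mathcal L$ on tensors supported in $\{b\leq-3\}$.

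Let $\chi$ be a cutoff function of $b$, supported in $\{b\leq-3\}$ and equal to $1$ on $\{b\leq-4\}$. For small $\e_0$ the map $h\mapsto-2\mathcal R(\chi(E+\mathcal Q(h)))$ is a contraction on a ball of radius $C\e_0$. Its fixed point is a smooth solution of $\mathcal N(h)=0$ on $\{b<-4\}$. By interior estimates $g'=g+h$ satisfies \eqref{eq:asymp}.

The depth function $b'$ of $g'$ satisfies $|b'-b|\leq C\e_0e^{\theta b}$. The upper bound follows by integrating along descending rays of $b$. The lower bound holds because $b-C\e_0e^{\theta b}$ is $1$-Lipschitz for $g'$. So $\{b'<-5\}$ is a collar, and on it $\Delta_{g'}b'\leq-n+C\e_0$ by Lemma~\ref{lem:riccati}.

Let $\eta=\mathcal B_gh$. With respect to $g'$, the equation and the Bianchi identity give
\begin{equation}\label{eq:soliton}
\Ric+ng'+\delta^*\eta=0,\qquad\nabla^*\nabla\eta=\Ric(\eta).
\end{equation}
Thus $\Delta|\eta|\geq(n-1)|\eta|$, while $\Delta e^{nb'}\leq C\e_0e^{nb'}$. Since $\eta\to0$ at $M$, the maximum principle gives $|\eta|\leq Ce^{nb'}$ on $\{b'\leq-6\}$. The system \eqref{eq:soliton} is elliptic in harmonic coordinates, and \eqref{eq:regular} follows on $\{b'<-7\}$. If $b\leq-10$ everywhere, then $\overline X$ is compact and \eqref{eq:soliton} holds on all of $X$. In this case the maximum principle gives $\eta=0$.
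\end{proof}

Most of the paper is devoted to the following result, which is proved in Section~\ref{sec:extend}.

\begin{thm}\label{thm:extend}
There is $\delta_n>0$ such that if \eqref{eq:Y} holds with $\delta\leq\delta_n$, and $(M,g_M)$ has a regular collar of depth $T$, then it has an $\e_0$-admissible collar of depth $T+10$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For very negative $T$, the metric $g_0$ on $M\times(0,e^T)$ is an $\e_0$-admissible collar of depth $T$. Proposition~\ref{prop:correct} followed by Theorem~\ref{thm:extend} increases the depth by $3$. After finitely many steps the depth exceeds $T_0+10$. Then Lemma~\ref{lem:riccati} and Proposition~\ref{prop:correct} give a Poincar\'e-Einstein metric satisfying $(i)$. This metric is a regular collar of every large depth, so $(ii)$ follows from Proposition~\ref{prop:decay1} below.

Suppose that $\pi_1(M)$ is finite. Then the universal cover of $\overline X$ has a compact boundary component. The interior of this cover is $\RR^{n+1}$ by the Cartan-Hadamard theorem, so it has only one end. Hence the cover is compact and $\pi_1(X)$ is finite. By Cartan's fixed point theorem $\pi_1(X)$ is trivial. By \eqref{eq:lip} below, large geodesic spheres are graphs over $M$, so $\overline X$ is diffeomorphic to a large closed geodesic ball.
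\end{proof}

The proof of Theorem~\ref{thm:extend} has three steps. In Section~\ref{sec:curv} we show that $|F|\leq Ce^{Nb}$, up to an error which tends to zero with $\delta$. In Section~\ref{sec:model} we deduce that large pieces of the collar are close to domains in $\HH^{n+1}$. In Section~\ref{sec:extend} we enlarge these domains and glue them together.

From now on $(X,g)$ is a regular collar of depth $0$, and \eqref{eq:Y} holds. We write $o(1)$ for a quantity tending to zero with $\delta$, uniformly over all such collars.

\section{The curvature of a regular collar}\label{sec:curv}

\subsection{A lower bound for areas}
We first localize the volume estimate of \cite{DJ,LQS}. As in \cite{MWYZ}, we compare volumes of regions rather than areas of spheres.

Let $A\subset X$ be compact, let $\ell\geq2$ and $c\in(0,1)$, and put
\[ \rho=\ell+d(A,\cdot),\quad U=\exp\Big(-\tfrac{n-2}2\big(\rho+b-\min_A(\rho+b)\big)\Big),\quad G=\{U>c/2\}. \]
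Then $\max U=1$. Assume that $b\leq-1$ on $G$. Since $b$ is $1$-Lipschitz, almost minimizing paths from $A$ to a point of $G$ stay in $G$. So minimizing geodesics exist, and $\rho+b$ is nondecreasing along them.

\begin{prop}\label{prop:area}
Let $\Sigma$ be a cooriented immersed hypersurface with image in $A$, and let $\Sigma^*\subset\Sigma$ be measurable. Suppose that the mean curvature is at most $n\coth\ell+z_0$ on $\Sigma^*$, where $z_0\geq0$. Suppose that each minimizing geodesic from $A$ to a point $q\in G\setminus A$ is the normal geodesic from a point of $\Sigma^*$, and that along it
\begin{equation}\label{eq:errors}
z_0\sinh^2\ell+\int|E|\sinh^2\rho\,d\rho\leq\frac{C_0c^{8/5}}{U(q)^{p-1}},\qquad z_0+\int|E|\,d\rho\leq\frac{C_0c}{U(q)}.
\end{equation}
Then $|\Sigma^*|\geq\big(\omega_n-C(c+\delta)^{0.99}\big)\sinh^n\ell$, where $C$ depends on $n$ and $C_0$.
\end{prop}
\begin{proof}
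For this proof we scale $g_M$ so that $\min_A(\rho+b)=\log2$.

We first extend $U$ to $M$. In this paragraph constants may depend on $X$ and $A$. Fix a thin layer $\{b\leq s\}$ disjoint from $A$. Let $\gamma$ be a minimizing geodesic from $A$ to a point of $G$ in the layer, and let $y=1+db(\gamma')$. When $\gamma$ last enters the layer we have $y\leq1$. After that, \eqref{eq:bphi} gives
\[ y'=-y(2-y)(1+O(r)),\qquad b'=y-1 . \]
So $y$ and $r$ decay exponentially. Also $(\log y-2b)'\leq Cr$, and therefore $y\leq Cr^2$. Where $\rho$ is differentiable we have $|\nabla(\rho+b)|^2=2y$, so
\begin{equation}\label{eq:lip}
|\nabla(\rho+b)|_g\leq Cr .
\end{equation}
Thus $\max(U,c/2)$ is Lipschitz for $\bar g$. Let $u$ be its boundary value on $M$. By following a descending ray we see that $\max u=1$.

Along a minimizing geodesic from $A$, write the mean curvature of the hypersurfaces parallel to $\Sigma$ as $n\coth\rho+z$. The Riccati equation gives
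\begin{equation}\label{eq:z}
(z\sinh^2\rho)'\leq|E|\sinh^2\rho .
\end{equation}
So $z\sinh^2\rho$ is at most the first quantity in \eqref{eq:errors}, and $\int z\,d\rho$ is at most the second.

Suppose that $u(x)>c$, and that a smooth function $e^{(n-2)\varphi/2}$ touches $u$ from above at $x$. The function $\rho+b_\varphi$ is nonincreasing along the descending rays of $b_\varphi$, so it is at least $\log2$ near $x$. Take a limit of minimizing geodesics from $A$ to points approaching $x$. By the decay of $r$ above, this is a minimizing ray converging to $x$. Near $x$ the function $\rho+b_\varphi$ is nondecreasing along this ray, with limit $\log2$, so it is equal to $\log2$. At these minimum points we get
\[ n\coth\rho+z+\Delta b_\varphi\geq0,\qquad e^{b_\varphi}=2e^{-\rho}. \]
Divide by $e^{2b_\varphi}$, let $\rho\to\infty$, and use \eqref{eq:bphi}. We obtain
\[ R_{e^{2\varphi}g_M}(x)\leq n(n-1)+2(n-1)C_0c^{8/5}u(x)^{1-p}. \]
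In other words, with $C_1=2(n-1)C_0$,
\begin{equation}\label{eq:sub}
-\tfrac{4(n-1)}{n-2}\Delta u+R_{g_M}u\leq n(n-1)u^{p-1}+C_1c^{8/5}\quad\text{on }\{u>c\}
\end{equation}
in the viscosity sense. Viscosity subsolutions of a linear equation with continuous right hand side are weak subsolutions (see \cite{Is}), so \eqref{eq:sub} also holds weakly.

The bound for $\int z$ controls the Jacobian of the normal exponential map of $\Sigma$. It gives
\[ \int_{G\cap\{\ell<\rho\leq t\}}e^{-C_1c/U}\,dV_g\leq\frac{|\Sigma^*|}{\sinh^n\ell}\int_\ell^t\sinh^n\rho\,d\rho . \]
Multiply by $n2^ne^{-nt}$ and let $t\to\infty$. Since $U^p=2^ne^{-n(\rho+b)}$, Fatou's lemma gives
\[ \int_{\{u>c\}}u^pe^{-C_1c/u}\,dV_{g_M}\leq\frac{|\Sigma^*|}{\sinh^n\ell}. \]
The next lemma completes the proof.
\end{proof}

\begin{lem}\label{lem:yamabe}
If $u$ is Lipschitz, $\max u=1$, and \eqref{eq:sub} holds weakly, then
\[ \mathcal V:=\int_{\{u>c\}}u^pe^{-C_1c/u}\geq\omega_n-C(c+\delta)^{0.99}, \]
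where $C$ depends on $n$ and $C_1$.
\end{lem}
\begin{proof}
Increasing $c$ preserves \eqref{eq:sub} and decreases $\mathcal V$. So we may assume that $\delta\leq c$. We may also assume that $c$ is small and $\mathcal V\leq\omega_n$. Let $k_j=2^{-j}$, and let $j_*$ be the last index with $k_j\geq c$. For $1\leq j\leq j_*$ put
\begin{gather*}
m_j=\int_{\{u>k_j\}}u^p,\qquad J_j=k_j\int_{\{u>k_j\}}u^{p-1},\qquad V_j=k_j^p\,|\{u>k_j\}|,\\
\Lambda_j=1+c^{8/5}k_j^{1-p},\qquad I_j=J_j+(\Lambda_j-1)V_j\leq\Lambda_jJ_j .
\end{gather*}
Note that $\sum J_j\leq2m_{j_*}\leq C$.

We test \eqref{eq:sub} against truncations of $u$, using $R_{g_M}>0$ and \eqref{eq:Y}. The right hand side of \eqref{eq:sub} is bounded, so Stampacchia's iteration gives $\frac12\leq C|\{u>\frac12\}|^{2/n}$. Thus $m_j\geq C^{-1}$. Next test against $v=(u-k_j)_+$. Since $\int v^p\geq m_j-pJ_j$,
\[ (1-\delta)\omega_n^{2/n}(m_j-pJ_j)_+^{2/p}\leq m_j+Cc^{8/5}\int_{\{u>k_j\}}u . \]
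It follows that
\begin{equation}\label{eq:mass}
\omega_n-m_j\leq C\Big(\delta+J_j+c^{8/5}\int_{\{u>k_j\}}u\Big)\leq C(\delta+\Lambda_jJ_j).
\end{equation}
For $i\geq j$ we have $\omega_n\geq\mathcal V\geq m_j-C_1J_j+e^{-C_1}(m_i-m_j)$. Therefore
\begin{equation}\label{eq:tail}
J_i\leq J_j+m_i-m_j\leq C(\delta+\Lambda_jJ_j)\qquad\text{for }i\geq j.
\end{equation}
Finally, testing against $\min((u-k_{j+1})_+,k_{j+1})$ gives $V_j\leq CI_{j+1}^{p/2}$. Since $J_j\leq\frac12J_{j-1}+CV_j$, we get
\begin{equation}\label{eq:rec}
I_j\leq\tfrac12I_{j-1}+\big(C\Lambda_jI_{j+1}^{p/2-1}\big)I_{j+1}.
\end{equation}

Fix a small $\tau>0$, and then a much smaller $\sigma>0$. Suppose that for $j_0\leq j\leq j_1$ we have $I_j\leq1$, and that the coefficient in parentheses in \eqref{eq:rec} is at most $\sigma$ for $j_0<j<j_1$. The discrete maximum principle then gives $I_j\leq(\frac12+\sigma)^{j-j_0}+(4\sigma)^{j_1-j}$. If $j_0\leq C$, this implies
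\begin{equation}\label{eq:Idecay}
I_j\leq Ck_j^{1-\tau}\qquad\text{for }j\leq(1-\tau)j_1 .
\end{equation}

Since $\sum J_j\leq C$, we can find a bounded $j_0$ with $J_{j_0}$ as small as we like. By \eqref{eq:tail} all later $J_i$ are small too. As $p-1\leq\frac95$, we have $\Lambda_j\leq2$ for $j\leq\frac89j_*$, so \eqref{eq:Idecay} holds with $j_1=\lfloor\frac89j_*\rfloor$. Now \eqref{eq:tail} gives $J_i\leq Cc^{0.88}$ for $i\geq j_1$.

If $n\geq9$, then $\Lambda_j\leq2$ for all $j$. If $n=7,8$, then $\Lambda_j\leq2c^{-0.2}$ and $\frac p2-1\geq\frac13$. So for $j\geq j_1$ we have $I_j\leq Cc^{0.68}$, and the coefficient in \eqref{eq:rec} is at most $Cc^{-0.2+0.68/3}\leq\sigma$. In both cases \eqref{eq:Idecay} holds with $j_1=j_*$.

Take $j=\lfloor(1-\tau)j_*\rfloor-1$. Then $J_j\leq Cc^{0.99}$. Using $V_i\leq CI_{i+1}^{p/2}$ and $\frac p2\leq\frac75$,
\[ c^{8/5}\int_{\{u>k_j\}}u\leq Cc^{8/5}\sum_{i\leq j}k_i^{1-p}V_i\leq Cc^{8/5}\sum_{i\leq j}k_i^{-1/2}\leq Cc . \]
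The lemma follows from \eqref{eq:mass}, because $\mathcal V\geq m_j-C_1J_j$.
\end{proof}

\subsection{Decay of the curvature}

\begin{prop}\label{prop:decay1}
There is $D_0=D_0(n)$ such that for small $\delta$, on $\{b\leq-D_0\}$ the injectivity radius is at least $1$, and $|\nabla^jF|\leq C_j(e^{2.05b}+\delta^{1/3})$ for all $j$.
\end{prop}
\begin{proof}
Let $b(q_0)=-D$ with $D$ large. We apply Proposition~\ref{prop:area} to the closed ball $A$ of radius $\ell=2$ about $q_0$, with $c=e^{-4.25D}$. We let $\Sigma$ be the immersed sphere $v\mapsto\exp_{q_0}2v$, and $\Sigma^*$ the set of unit vectors $v$ whose geodesics minimize up to time $2$. By \eqref{eq:z} we can take $z_0=Ce^{-nD}$.

Let $q\in G$ and $f=\rho(q)+b(q)$. Then $U(q)=e^{-(n-2)(f+D)/2}$, and so $f\leq0.7D+1$ because $n\geq7$. At $q$, and along any minimizing geodesic from $A$ to $q$, we have $b\leq\min(\rho-D,f-\rho)$. In particular $b\leq-1$ on $G$. By \eqref{eq:regular},
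\[ \int|E|\sinh^2\rho\leq Ce^{-nD}e^{(n+2)(f+D)/2},\qquad\int|E|\leq Ce^{n(f-D)/2}\leq\frac{Ce^{-(n-2)D}}{U(q)}. \]
This verifies \eqref{eq:errors}.

Let $S^\circ(t)$ be the trace-free shape operator of the geodesic spheres along $\exp_{q_0}tv$, and let $I(v)=\int_0^2t(2-t)|S^\circ|^2dt$. Keep the term $-|S^\circ|^2\sinh^2t$ which was dropped in \eqref{eq:z}. We find that the area element of $\Sigma$ is at most $\exp(Ce^{-nD}-I(v)/C)\sinh^n2\,dv$. Proposition~\ref{prop:area} therefore gives
\[ |\Sp^n\setminus\Sigma^*|+\int_{\Sp^n}I(v)\,dv\leq C(c+\delta)^{0.99}. \]

If there were a geodesic loop of length less than $2$ at $q_0$, then by hinge comparison $\Sigma^*$ would miss a cap of definite size around its initial direction. The curvature is negative, so this bounds the injectivity radius.

We have $S^\circ(t)=-\frac t3F^\circ(v)+O(t^2)$, where $F^\circ(v)$ is the trace-free part of $F(\cdot,v,v,\cdot)$ on $v^\perp$. All derivatives of $S^\circ$ are bounded on $[0,2]$, so interpolation gives $|F^\circ(v)|\leq CI(v)^{0.495}$. The tensors $F(\cdot,v,v,\cdot)$ determine $F$, and their traces are $E(v,v)$. Integrating over $v$, we get $|F(q_0)|\leq C(c+\delta)^{0.49}$. Since $0.49\times4.25>2.05$, another interpolation gives the estimates for all $j$.
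\end{proof}

We now improve the exponent from above $2$ to above $3$. Write $\mathcal A_Lf(q)$ for the average of $f(\exp_qLv)$ over unit vectors $v$.

\begin{lem}\label{lem:mean}
Let $L\geq1$. If $D$ is large and $\delta$ is small, depending on $L$, then for $2\leq s\leq3.25$ we have $\mathcal A_Le^{sb}\leq Ce^{-sL}e^{sb}$ on $\{b\leq-D+1\}$. The constant $C$ is independent of $L$.
\end{lem}
\begin{proof}
Take a sequence with $\delta\to0$ and $b(q)\to-\infty$. By Proposition~\ref{prop:decay1} the metrics $\exp_q^*g$ converge to the hyperbolic metric. By Lemma~\ref{lem:riccati}, any limit $f$ of the functions $e^{s(b-b(q))}$ satisfies $\Delta f\leq-s(n-s)f$. So the spherical means of $f$ are bounded by the radial solution of the corresponding equation. At radius $L$ this solution is the average of $(\cosh L-v_1\sinh L)^{-s}$ over $v\in\Sp^n$, which is at most $Ce^{-sL}$ because $s<n/2$. The lemma follows by contradiction.
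\end{proof}

\begin{prop}\label{prop:decay2}
On $\{b\leq-2\}$ we have $|\nabla^jF|\leq C_je^{Nb}+o(1)$ for all $j$.
\end{prop}
\begin{proof}
We claim that if $L\geq1$ and $b(q)\leq-D(L)$, then
\begin{equation}\label{eq:meanF}
|F(q)|\leq Ce^{2L}\mathcal A_L|F|(q)+\mathrm{Err},
\end{equation}
where $\mathrm{Err}$ denotes a quantity bounded by $C_Le^{4b(q)}+o(1)$. By Proposition~\ref{prop:decay1}, terms quadratic in $F$ and its derivatives are of this size. So are terms linear in $E$.

Write $\exp_q^*g=dt^2+\sinh^2t\,(g_{\Sp^n}+h(t))$, so that $h=-\frac{t^2}3F(\cdot,v,v,\cdot)+O(t^3)$ at $v\in\Sp^n$. For an algebraic Weyl tensor $W$ of unit norm, $k=W(\cdot,v,v,\cdot)$ is a transverse traceless tensor on $\Sp^n$ with $\nabla^*\nabla k=2nk$. Let $y(t)=\int_{\Sp^n}\langle h(t),k\rangle$. Up to pure trace and quadratic terms, the tangential part of $E$ is
\[ (D\Ric_{\Sp^n}-(n-1))h-\tfrac12\sinh^2t\,(h''+n\coth t\,h'). \]
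The adjoint of the first operator sends $k$ to $\frac12(\nabla^*\nabla+2)k$. Pairing with $k$ gives
\[ y''+n\coth t\,y'-\frac{2(n+1)}{\sinh^2t}\,y=t\cdot\mathrm{Err}. \]
Here the factor $t$ appears because the error is controlled in $C^1$, and the left side vanishes at $t=0$, as $y=y_2t^2+O(t^3)$. The homogeneous solution asymptotic to $t^2$ is increasing, so $|y_2|\leq C|y(L)|+\mathrm{Err}$. Choosing $W$ proportional to the Weyl tensor at $q$, we get $|F(q)|\leq C|y(L)|+\mathrm{Err}$.

Let $\mathcal W$ be the linearized Weyl curvature operator of $\Sp^n$. By the second Bianchi identity, on transverse traceless tensors $\mathcal W^*\mathcal W$ is a positive multiple of $(\nabla^*\nabla+n)(\nabla^*\nabla+2)$. Hence $|y(L)|\leq C\|\mathcal Wh(L)\|_{L^1}$. In the Gauss equation for the sphere $t=L$, the terms linear in $h'$ have no Weyl part. So $|\mathcal Wh(L)|\leq C\sinh^2L\,|F|+\mathrm{Err}$ pointwise, and \eqref{eq:meanF} follows.

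Now fix $L$ large, and then $D$. Suppose that on $X$
\begin{equation}\label{eq:iterate}
|F|\leq\alpha e^{2.05b}+\alpha'e^{3.25b}+o(1).
\end{equation}
By \eqref{eq:meanF} and Lemma~\ref{lem:mean}, on $\{b\leq-D\}$ the same holds with $\alpha/2$ and $\alpha'/2+C_L$ in place of $\alpha$ and $\alpha'$. So if $\alpha'=\max(2C_L,e^{3.25D})$, then \eqref{eq:iterate} holds on $X$ with $\alpha$ halved. Starting from Proposition~\ref{prop:decay1}, repeat this a number of times which tends to infinity slowly as $\delta\to0$. We obtain $|F|\leq Ce^{3.25b}+o(1)$, and interpolation completes the proof.
\end{proof}

\section{Comparison with hyperbolic space}\label{sec:model}

\subsection{Pushing simplices towards infinity}
We would like to estimate the holonomy around a loop by pushing a spanning disc towards $M$. There need not be a continuous choice of descending direction, so we use random directions instead.

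Fix a small $\lambda=\lambda(n)>0$. Given $D$, choose a maximal $\lambda$-separated subset of $\{b\leq-D\}$, and call its points vertices. A {\em simplex} is a set of at most three vertices, of diameter at most $10\lambda$. We realize simplices in $X$ using the Riemannian center of mass.

\begin{lem}\label{lem:push}
Let $L$ be large. Suppose that $D\geq L+3$ is large and $\delta$ is small, depending on $L$. Then we can assign to each simplex $\sigma$ of dimension $d$ a simplicial map $\sigma^*$ from a subdivision of $\sigma$ with at most $Ce^{dL}$ vertices, compatibly with faces, such that for $a\in\sigma$
\begin{equation}\label{eq:push}
\sum_{\text{vertices of }\sigma^*}e^{Nb}\leq Ce^{(d-N)L}e^{Nb(a)} .
\end{equation}
Here $C$ is independent of $L$. Moreover $\sigma$ and $\sigma^*$ are joined by $C_L$-Lipschitz homotopies, compatible with faces, which lift under $\exp_a$ to the ball of radius $L+1$.
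\end{lem}
\begin{proof}
Choose independent, uniformly distributed unit vectors $\xi_a$ at the vertices. At the point $\sigma(s)$ with barycentric coordinates $(s_a)$, let $v(s)=\sum s_a\xi_a$, where the $\xi_a$ are transported along short geodesics. Define
\[ \Phi(s)=\exp_{\sigma(s)}\big(Lv(s)/|v(s)|\big). \]
For fixed $s$, the event $|v(s)|<c_0$ has probability at most $Cc_0^n$. Since $v$ is uniformly Lipschitz, the event $\min|v|<c_0$ has probability at most $Cc_0^{n-2}$.

Outside this event $\Phi$ has Lipschitz constant at most $Ce^L/c_0$, since the curvature is as close to $-1$ as we wish. Subdivide all simplices regularly, with mesh comparable to $c_0e^{-L}$, so that adjacent grid points have images within distance $\lambda$. For each grid point $s$, the vector $v(s)/|v(s)|$ is uniformly distributed. By Lemma~\ref{lem:mean}, the expectation of $\sum_se^{Nb(\Phi(s))}$ is at most $C_{c_0}e^{(d-N)L}e^{Nb(a)}$.

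Call $\sigma$ bad if $\min|v|<c_0$, or if this sum exceeds $c_0^{-1}$ times its expectation. This event has probability at most $Cc_0$, and it is independent of all but a bounded number of the others. Fix $c_0=c_0(n)$ small. By the Lov\'asz local lemma \cite[Chapter 5]{AS}, any finite collection of bad events can be avoided. By compactness all of them can.

For large $L$, all grid points now satisfy $b(\Phi(s))\leq b(a)-1$. Define $\sigma^*$ by moving each $\Phi(s)$ to a nearest vertex. The homotopy follows the geodesics used to define $\Phi$, and then short geodesics.
\end{proof}

We fix $L$ so large that $Ce^{(3-N)L}\leq\frac12$ for the constants $C$ independent of $L$ which occur in the next two proofs. The constant $D$ will be fixed in Proposition~\ref{prop:flat}.

\begin{lem}\label{lem:path}
Let $\gamma$ be a path in $\{b<-3D\}$ whose endpoints lie in $\{b\leq s\}$. Then $\gamma$ is homotopic with fixed endpoints, within $\{b\leq-2D-1\}$, to a path along which $\int e^{2b}\leq C_Le^{2s}$. The lengths of the tracks of the homotopy are bounded in terms of $s$ and the length of $\gamma$.
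\end{lem}
\begin{proof}
Approximate $\gamma$ by an edge path, and replace each edge $\sigma$ by $\sigma^*$. By \eqref{eq:push} and H\"older's inequality, the sum of $e^{2b}$ over the path is multiplied by at most $Ce^{-L}\leq\frac12$. Repeat until this sum is less than $e^{2s}$. At each step we join the old endpoints to the new ones by the tracks of the homotopy. At the $k$-th step these contribute at most $C_L2^{-k}e^{2s}$.
\end{proof}

\subsection{Removing the curvature}

\begin{prop}\label{prop:flat}
For a suitable $D=D(n)$ there is a metric $\hat g$ on $\{b<-D-1\}$ such that for all $j$
\[ |\nabla^j(\hat g-g)|\leq C_je^{Nb}+o(1),\qquad|\nabla^jF_{\hat g}|=o(1). \]
The constants $C_j$ do not change if $D$ is increased.
\end{prop}
\begin{proof}
On $\mathcal T=TX\oplus\RR$ consider the standard Cartan connection
\[ \nabla_v(w,f)=(\nabla_vw+fv,\ v(f)+g(v,w)). \]
It preserves the Lorentzian form $|w|^2-f^2$, its curvature is $F$, and $e=(0,1)$ satisfies $\nabla_ve=v$. We measure norms using $|w|^2+f^2$.

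A discrete connection assigns to each edge a Lorentz isometry $\tau(a,a'):\mathcal T_{a'}\to\mathcal T_a$, with $\tau(a',a)=\tau(a,a')^{-1}$. Let $\tau_0$ be parallel transport along edges. Let $t_a:\mathcal T_{a^*}\to\mathcal T_a$ be parallel transport along the track of the vertex $a$ in Lemma~\ref{lem:push}. For an edge $\sigma=aa'$ define
\[ (\mathcal P\tau)(a,a')=t_a\,\tau(\sigma^*)\,t_{a'}^{-1}, \]
where $\tau(\sigma^*)$ is the product along the path $\sigma^*$. Let $\tau_k=\mathcal P^k\tau_0$, and let $\Omega_k$ be the holonomy of $\tau_k$ around a triangle, minus the identity. We claim that for each fixed $k$
\begin{equation}\label{eq:tauk}
|\tau_k-\tau_0|\leq2C_Le^{Nb}+o(1),\qquad|\Omega_k|\leq C2^{-k}e^{Nb}+o(1).
\end{equation}

By Proposition~\ref{prop:decay2} and the homotopies of Lemma~\ref{lem:push}, we have $|\Omega_0|\leq Ce^{Nb}+o(1)$ and $|\tau_1-\tau_0|\leq C_Le^{Nb}+o(1)$. Suppose that \eqref{eq:tauk} holds for $k$, and let $a\in\sigma$. Consider transport from $a$ to $a^*$, followed by transport along a simple path in the subdivision, using $\tau_k$ or $\tau_0$. The whole path lifts to the ball of radius $L+1$ in $T_aX$, and has length at most $C_L$. So if $D$ is large depending on $L$, this transport is close to the corresponding one in $\HH^{n+1}$. Up to rotations, that is a boost by a distance at most $L+1$. Hence its adjoint action on $\mathfrak{so}(n+1,1)$ has norm at most $Ce^L$.

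Now $(\mathcal P\tau_k)(\mathcal P\tau_0)^{-1}$ on an edge $\sigma$ is a product of conjugates, by such transports, of the values of $\tau_k\tau_0^{-1}$ on the edges of $\sigma^*$. By \eqref{eq:push},
\[ |\tau_{k+1}-\tau_1|\leq Ce^{(2-N)L}\cdot2C_Le^{Nb}+o(1). \]
In the same way, the holonomy of $\tau_{k+1}$ around a triangle $\sigma$ is a product of conjugates of the holonomies of $\tau_k$ around the triangles of $\sigma^*$. So the coefficient of $e^{Nb}$ in the bound for $\Omega_k$ is multiplied by at most $Ce^{(3-N)L}\leq\frac12$. This proves \eqref{eq:tauk}.

Let $\tau=\tau_k$, where $k\to\infty$ slowly as $\delta\to0$. Then all holonomies of $\tau$ around triangles are within $o(1)$ of the identity. Let $\chi_a$ be a partition of unity with bounded derivatives, supported in the balls $B(a,2\lambda)$. For $q\in B(a,3\lambda)$, let $f_a(q)$ be the point of the unit hyperboloid in $\mathcal T_a$ which is a positive multiple of
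\[ \sum_{a'}\chi_{a'}(q)\,\tau(a,a')\,e_{a'}(q). \]
Here $e_{a'}(q)$ is the transport of $e(q)$ to $a'$ along the short geodesic. Since $\nabla e$ is the identity, $f_a^*g_\HH=g+O(e^{Nb})+o(1)$ in every $C^j$. On overlaps $f_a=\tau(a,a')f_{a'}+o(1)$ in every $C^j$. So $\hat g=\sum\chi_af_a^*g_\HH$ has the required properties.
\end{proof}

\subsection{The limit spaces}
Let $\mathcal H$ be the set of $1$-Lipschitz functions $\beta$ on $\HH^{n+1}$ which have a descending ray from every point, and which satisfy
\begin{equation}\label{eq:horo}
e^{(n-2)\beta/2}\text{ is superharmonic on every horosphere.}
\end{equation}
Up to adding constants, $\mathcal H$ is compact under locally uniform convergence. Fix a point $o\in\HH^{n+1}$.

The next result is an analogue of the theorem of Schoen-Yau \cite{SY} on injectivity of the developing map. We work in the interior, since we have no control of the manifolds $M$ in the limit.

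\begin{prop}\label{prop:model}
There is $D_1=D_1(n)$ with the following property. Let $X_i$ be regular collars with $\delta_i\to0$, and let $q_i\in X_i$ be points with $b(q_i)$ bounded and less than $-D_1-2$. After passing to a subsequence, there are $\beta\in\mathcal H$ and embeddings $\phi_i$ of an exhaustion of $\{\beta<-D_1\}$ into $X_i$ such that $\phi_i(o)=q_i$, the metrics $\phi_i^*\hat g$ converge smoothly to $g_\HH$, and $|b\circ\phi_i-\beta|\leq\frac1{10}$.
\end{prop}
\begin{proof}
Let $(Z,g,\hat g,b)$ be a connected pointed Cheeger-Gromov limit of the sets $\{b<-2D\}$. We take $Z$ maximal. That is, paths from $q_i$ of bounded length, on which $b\leq s<-2D$, lie in the image of a fixed compact subset of $Z$. The metric $\hat g$ on $Z$ is hyperbolic, and $\hat g-g=O(e^{Nb})$ in $C^1$. With respect to $g$, the function $b$ has descending rays, and $\Delta b\leq-n+Ce^{nb}$ in the viscosity sense.

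Let $\beta_s=s+d_{\hat g}(\cdot,\{b\leq s\})$, and let $\beta$ be a subsequential limit as $s\to-\infty$. As in the proof of Proposition~\ref{prop:correct}, $|\beta-b|\leq Ce^{Nb}$. We may assume that this is less than $\frac1{20}$. With respect to $\hat g$ the function $\beta$ is $1$-Lipschitz, and it has descending rays from all points of $\{b<-2D-1\}$.

\smallskip
{\em Step 1. On $\{b<-2D-1\}$, the function $\beta$ satisfies \eqref{eq:horo} locally.}
The function $\beta_s$ is locally semiconcave on $\{b>s\}$. Let $q$ be a point of a fixed compact set at which it is twice differentiable. Let $\mu_1,\ldots,\mu_n$ be the eigenvalues of its Hessian on $(\nabla\beta_s)^\perp$, and let $t=\beta_s(q)-s$. Decrease the $\mu_i$ by an arbitrarily small amount. They are then less than $\coth t$, and they are the principal curvatures of a smooth hypersurface through $q$ on which $\beta_s\geq\beta_s(q)$.

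The parallel hypersurface at distance $t$ touches $\{b\leq s\}$ from outside. Its principal curvatures are $\mu_i'=(\mu_i-\tanh t)/(1-\mu_i\tanh t)\geq-\coth t$. The signed $g$-distance to this hypersurface touches $b-s$ from below. So the viscosity inequality, and the bound for $\hat g-g$, give
\[ \sum(1+\mu_i')\leq Ce^{-Nt}(1+\max|\mu_i'|). \]
It follows that $1+\mu_i'=O(e^{-2t})$, and in particular $\mu_i<1$. Moreover
\[ \sum\frac{1+\mu_i}{1-\mu_i}=e^{2t}\sum\frac{1+\mu_i'}{1-\mu_i'}\leq Ce^{(2-N)t}. \]
Thus $\sum(1-\mu_i)^{-1}\leq n/2$, up to an error which tends to zero as $s\to-\infty$. We suppress this error below.

Let $\nu$ be the outer unit normal of a horosphere through $q$. Let $\nu_i$ be its components in the eigendirections, and $\nu_0=\langle\nu,\nabla\beta_s\rangle$. The intrinsic Laplacian of the horosphere is $\Delta-\nabla^2_{\nu\nu}-n\nabla_\nu$. Applied to $e^{(n-2)\beta_s/2}$, it gives a positive multiple of
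\begin{equation}\label{eq:alg}
\sum(1-\nu_i^2)\mu_i-n\nu_0+\tfrac{n-2}2(1-\nu_0^2).
\end{equation}
Put $x=1-|\nu_0|$. By concavity $\sum(1-\nu_i^2)^{1/2}\geq n-x$. The Cauchy-Schwarz inequality then gives $\sum(1-\nu_i^2)(1-\mu_i)\geq\frac2n(n-x)^2$. So \eqref{eq:alg} is at most
\[ n-\tfrac2n(n-x)^2+n(1-x)+\tfrac{n-4}2(2x-x^2)=-\big(\tfrac2n+\tfrac{n-4}2\big)x^2\leq0 . \]
By semiconcavity the resulting inequality holds in the sense of distributions, for each foliation by horospheres. Letting $s\to-\infty$ and using the continuity of $\beta$, we get \eqref{eq:horo}.

\smallskip
{\em Step 2. Injectivity.}
Let $\dev:\widetilde Z\to\HH^{n+1}$ be the developing map of the universal cover, sending a lift of the base point to $o$. Let $Z_1\subset\widetilde Z$ be the component of $\{b<-3D\}$ containing this lift. We claim that for large $D_1=D_1(n)$, the map $\dev$ is injective on $Z_1\cap\{\beta<-D_1\}$. We will use that $\dev$ maps any relatively compact ball isometrically onto a ball.

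If the claim fails, Lemma~\ref{lem:path} gives a unit speed path $\gamma:[0,\ell]\to\widetilde Z$ with distinct endpoints, such that $\dev\circ\gamma$ is closed and
\[ \mathcal I(\gamma):=\int_0^\ell e^{2\beta(\gamma(t))}dt\leq Ce^{-2D_1}. \]
Necessarily $\ell\geq1$. Let $\mathcal C$ be the set of paths $\gamma'$ in $\widetilde Z$ with distinct endpoints such that $\dev\circ\gamma'$ is congruent to $\dev\circ\gamma$. Let $\gamma_k$ be a minimizing sequence for $\mathcal I$ in $\mathcal C$. Since $\beta$ is $1$-Lipschitz, $\beta\leq-D_1+C<-3D$ on $\gamma_k$. The infimum is positive. Otherwise $\gamma_k$ would eventually lie in a relatively compact ball of radius $\ell+1$, and would be closed.

After composing $\dev$ with isometries depending on $k$, all $\gamma_k$ develop onto the same path $x(t)$. Push $\beta$ forward from the unit ball about $\gamma_k(t)$, and take a limit in $k$. We obtain functions $\beta^t$ on $B(x(t),1)$, continuous in $t$, which satisfy \eqref{eq:horo} and have descending segments. For isometries $\Theta$ in a fixed neighborhood of the identity, the path $\Theta\circ x$ lifts to an element of $\mathcal C$ near $\gamma_k$. Therefore
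\[ \Theta\mapsto\int_0^\ell e^{2\beta^t(\Theta x(t))}dt \]
has a local minimum at the identity.

Restrict $\Theta$ to the group $\RR^n$ of parabolic translations fixing a point at infinity. Since $2<\frac{n-2}2$, each integrand is superharmonic on this group. By the minimum principle the integral is constant near the identity, so each integrand is harmonic there. A positive harmonic function is constant if a power greater than one of it is superharmonic. So $\beta^t$ is constant, in a uniform neighborhood of $x(t)$, on every horosphere through $x(t)$. These horospheres cover a neighborhood of $x(t)$. This contradicts the existence of a descending segment.

\smallskip
{\em Step 3. Extending $\beta$.}
Identify $Z_1\cap\{\beta<-D_1\}$ with its image $\mathcal U\subset\HH^{n+1}$, and fix $s<-D_1$. The set $\mathcal U$ contains the hyperbolic ball of radius $-D_1-s$ about each point of $\{\beta\leq s\}$. So $s+d_\HH(\cdot,\{\beta\leq s\})$ agrees with $\beta$ on $\mathcal U\cap\{\beta>s\}$, and is at least $-D_1$ outside $\mathcal U$. We use it to extend $\beta$ to $\HH^{n+1}$. Then $\mathcal U=\{\beta<-D_1\}$, and $\beta$ is $1$-Lipschitz with descending rays.

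If $y\in\mathcal U$ lies on a descending ray from $x$, then $\beta(\Theta x)\leq\beta(\Theta y)+d(x,y)$ for all parabolic translations $\Theta$, with equality at the identity. So the mean value inequality at $y$ implies the one at $x$. Hence $\beta\in\mathcal H$.

\smallskip
{\em Step 4. The holonomy is trivial.}
The deck transformations preserving $Z_1$ form a group $\Gamma$ of isometries of $\HH^{n+1}$. It preserves $\beta$ and acts freely on $\mathcal U$, and $\mathcal U/\Gamma$ is an open subset of $Z$. It remains to show that $\Gamma$ is trivial. If not, the Dirichlet domain $\mathcal D$ centered at $o$ contains at most a fraction $1-c_1$ of each large sphere about $o$, for some $c_1>0$.

Fix a small $c>0$, and let $K=\beta(o)+1+\frac2{n-2}\log\frac2c$. For large $\ell$, and then large $i$, apply Proposition~\ref{prop:area} to the image $A\subset X_i$ of
\[ \{x:\ d(o,x)\leq\ell,\ \beta(x)\leq K+1-\ell\}. \]
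A descending ray from $o$ shows that $\min_A(\rho+b)\leq\beta(o)+1$. So $\rho+b<K$ on $G$. Let $\Sigma=\{d(o,\cdot)=\ell,\ \beta<K+1-\ell\}$ and $\Sigma^*=\Sigma\cap\mathcal D$. A minimizing geodesic from $A$ to a point of $G\setminus A$ starts at a boundary point of $A$ with $b<K-\ell$. No lift of such a point is at distance less than $\ell$ from $o$, so it comes from $\Sigma^*$.

Since $\hat g-g=O(e^{Nb})$, we can take $z_0=Ce^{N(K-\ell)}$. Also $|E|\leq Ce^{n(K-\rho)}$ on $G$. As $N>2$, the bounds \eqref{eq:errors} hold with $C_0=1$ once $\ell$ is large. Letting $i\to\infty$ and then $\ell\to\infty$, we get $(1-c_1)\omega_n\geq\omega_n-Cc^{0.99}$. For small $c$ this is a contradiction.
\end{proof}

\begin{lem}\label{lem:connected}
If $\beta\in\mathcal H$, then each sublevel set $\{\beta<s\}$ is connected.
\end{lem}
\begin{proof}
Any two points lie on a common horosphere, so it suffices to work on a horosphere $\RR^n$. Let $O$ be a component of $\{\beta<s\}$ there. The function equal to $e^{(n-2)s/2}-e^{(n-2)\beta/2}$ on $O$, and to zero elsewhere, is bounded and subharmonic. Its averages over large balls therefore tend to its supremum. So $O$ has density one at infinity, and there is only one such component.
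\end{proof}

\section{Extending the collar}\label{sec:extend}

We now prove Theorem~\ref{thm:extend}, with $T=0$. We cut $X$ near a level $b=\kappa$, and attach a manifold assembled from the models of Proposition~\ref{prop:model}. The number $\kappa<-D_1-10$ will be chosen at the end, depending only on $n$. The terms $o(1)$ and the word ``bounded'' may depend on $\kappa$, but constants $C$ do not. Estimates for maps and metrics hold in every $C^j$.

\subsection{The local models}
Let $S$ be a maximal $\lambda$-separated subset of $\{|b-\kappa|\leq5\}$, and let $S_0=S\cap\{|b-\kappa|\leq4\}$. These sets are finite. If $S_0$ is empty, nothing will be attached. By Proposition~\ref{prop:model}, for each $a\in S_0$ there are $\beta_a\in\mathcal H$ and an embedding
\[ \phi_a:B(o,R)\cap\{\beta_a<-D_1-1\}\to X \]
with $\phi_a(o)=a$, $\phi_a^*\hat g=g_\HH+o(1)$ and $|b\circ\phi_a-\beta_a|\leq\frac1{10}$. Here $R\to\infty$ as $\delta\to0$.

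\begin{lem}\label{lem:compat}
Suppose that $a,a'\in S_0$, and that $\phi_a^{-1}(a')$ is defined and at bounded distance from $o$. Then there is an isometry $\Theta=\Theta_{aa'}$ of $\HH^{n+1}$ such that $\phi_a^{-1}\phi_{a'}=\Theta+o(1)$ on bounded subsets of $\{\beta_{a'}\leq-D_1-3\}$. The same holds for $\Theta^{-1}$ with $a,a'$ interchanged. On bounded subsets of $\HH^{n+1}$ we have $|\beta_a\circ\Theta-\beta_{a'}|\leq\frac15+o(1)$.
\end{lem}
\begin{proof}
It is enough to consider sequences with $\delta\to0$ along which $\beta_a$ and $\beta_{a'}$ converge in $\mathcal H$, and $\phi_a^{-1}\phi_{a'}$ converges near $o$ to an isometry $\Theta$. The convergence propagates along any path in $\{\beta_{a'}<-D_1-2\}$. Indeed, on the corresponding path in the other chart $\beta_a<-D_1-\frac95$, so we stay inside the domain of $\phi_a$. By Lemma~\ref{lem:connected} such paths reach every point of the sublevel set. The same argument applies to the inverse map.

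On these sublevel sets both functions are within $\frac1{10}$ of $b$. From any other point we can follow a descending ray of one function, and use that the other is $1$-Lipschitz. This gives the last estimate.
\end{proof}

\subsection{Gluing the models}
We realize the models as almost coincident submanifolds of a Euclidean space, and average them. Kleiner-Lott \cite{KL} use a construction of this kind for their cloudy submanifolds.

Let $\varrho=20-\kappa$. Choose a smooth function $\psi$ with $\psi'<0$ on $[1,\cosh(\varrho+5))$, which vanishes beyond this interval. For $a\in S_0$ define $\Psi_a:B(o,\varrho+3)\to\RR^S$ by
\[ \Psi_a(x)_{a'}=\psi\big(\cosh d(x,\phi_a^{-1}a')\big), \]
where the coordinate is zero if $a'$ is not in the image of $\phi_a$. Only a bounded number of coordinates are nonzero.

Since $\lambda$ is small, $\phi_a^{-1}(S)$ contains $n+2$ points close to the vertices of a fixed regular simplex in $B(o,\frac12)$. In the hyperboloid model the corresponding functions $\cosh d$ form a basis of linear coordinates. So these $n+2$ coordinates of $\Psi_a$ already define a uniformly bi-Lipschitz embedding. All derivatives of $\Psi_a$ are bounded.

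Suppose that $\Psi_a(x)$ and $\Psi_{a'}(y)$ are closer than a small constant depending on $\kappa$. Then the $a'$ coordinate of $\Psi_a(x)$ is nonzero, so Lemma~\ref{lem:compat} applies. It gives $\Psi_a\circ\Theta_{aa'}=\Psi_{a'}+o(1)$, and it follows that $x$ is close to $\Theta_{aa'}y$. Thus there is $\sigma=\sigma(\kappa)>0$ with the following property. In the $10\sigma$-ball about any point of
\[ \mathcal K=\bigcup_{a\in S_0}\Psi_a(B(o,\varrho+2)), \]
those images of the $\Psi_a$ which contribute to $\mathcal K$ there are graphs with bounded derivatives, within $o(1)$ of each other.

Take a maximal $\frac\sigma4$-separated set of points $z\in\mathcal K$. On the $\frac\sigma4$-neighborhood of $\mathcal K$, take a partition of unity $\chi_z$ with bounded derivatives and supports in $B(z,\sigma)$. For each $z$ choose one of these graphs through $z$. Let $\pi_z$ be the nearest point projection onto it, and let $Q_z(w)$ be the orthogonal projection onto its normal space at $\pi_z(w)$. Let $Q(w)$ be the spectral projection of $\sum\chi_zQ_z(w)$ for the eigenvalues near $1$, and define
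\[ \mathcal Y=\Big\{w:\ Q(w)\sum_z\chi_z(w)\big(w-\pi_z(w)\big)=0\Big\}. \]
Near $z$ we have $Q=Q_z+o(1)$. So applying $Q_z$ to this equation gives an equivalent one, which is an $o(1)$ perturbation of $w-\pi_z(w)=0$. By the implicit function theorem $\mathcal Y$ is a smooth $(n+1)$-manifold, and locally it is an $o(1)$ normal graph over the image of each $\Psi_a$. We obtain embeddings
\[ \iota_a=\Psi_a+o(1):B(o,\varrho+1)\to\mathcal Y, \]
whose transition maps are $\Theta_{aa'}+o(1)$.

On $\mathcal Y'=\bigcup\iota_a(B(o,\varrho))$, combine the hyperbolic metrics and the functions $\beta_a$ using a partition of unity with bounded derivatives. We get a metric $\tilde g$ and a continuous function $\tilde b$ with
\begin{equation}\label{eq:tilde}
\iota_a^*\tilde g=g_\HH+o(1),\qquad|\tilde b\circ\iota_a-\beta_a|\leq\tfrac14 .
\end{equation}

The set $\{\kappa-3\leq\tilde b\leq13\}\subset\mathcal Y'$ is compact. To see this, let $\iota_a(x)$ be a point of it. If $\beta_a(x)>\kappa$, follow a descending ray of $\beta_a$ to the level $\kappa$. In either case we find that $x$ is within distance $14-\kappa$ of $\phi_a^{-1}(a')$ for some $a'\in S_0$. So the set is a closed subset of the finite union of the compact sets $\iota_{a'}(\overline{B}(o,\varrho-1))$.

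\subsection{The proof of Theorem~\ref{thm:extend}}
On the slab $\{|b-\kappa|<\frac72\}\subset X$ take a partition of unity $\chi_a$, $a\in S_0$, with bounded derivatives and supports in $B(a,2\lambda)$. Let $\jmath$ be the map $\sum\chi_a\Psi_a\circ\phi_a^{-1}$ followed by the nearest point projection to $\mathcal Y$. Then $\jmath\circ\phi_a=\iota_a+o(1)$. Two points with the same image therefore lie in a common chart and are $o(1)$ apart, so they coincide. Thus $\jmath$ is an embedding, with $\jmath^*\tilde g=\hat g+o(1)$.

By \eqref{eq:tilde} we have $|\tilde b\circ\jmath-b|\leq\frac25$, and the image of $\jmath$ contains $\{|\tilde b-\kappa|\leq3\}$. Interpolate between $\tilde b$ and $b$ in the region $|b-\kappa|<3$, so that $\tilde b\circ\jmath=b$ where $|b-\kappa|\leq\frac52$. Then $\jmath$ maps $\{|b-\kappa|<2\}$ onto $\{|\tilde b-\kappa|<2\}$. Glue along these sets to form
\[ X'=\{b<\kappa+2\}\cup_\jmath\{\kappa-2<\tilde b<13\}. \]
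The functions $b$ and $\tilde b$ fit together to give a continuous function, still called $\tilde b$. Since the overlap is exactly $\{|\tilde b-\kappa|<2\}$, the manifold $X'$ is Hausdorff. The sets $M\cup\{\tilde b\leq s\}$ are compact for $s<13$.

Let $g'$ be equal to $g$ on $\{\tilde b\leq\kappa-1\}$ and to $\tilde g$ on $\{\tilde b\geq\kappa+1\}$. In between, interpolate with a cutoff function whose derivatives are bounded independently of $\kappa$. By Propositions~\ref{prop:decay2} and~\ref{prop:flat},
\begin{equation}\label{eq:final}
|\nabla^jF_{g'}|\leq Ce^{N\kappa}+o(1)\quad\text{on }X',\qquad j\leq2 .
\end{equation}
In addition $g'=\tilde g+O(e^{N\kappa})+o(1)$ on $\{\tilde b\geq\kappa-1\}$.

The depth function $b'$ of $g'$ equals $b$ on $\{\tilde b\leq\kappa-1\}$. Elsewhere it is $\kappa-1$ plus the distance to this set. Suppose that $\kappa-1<b'(q)<10$. Then $q$ is joined to the level $\kappa-1$ by a path of length less than $11-\kappa$. If $\kappa$ is very negative and $\delta$ is small, this path stays in a single chart $\iota_a(B(o,\varrho))$. Since $\beta_a$ is $1$-Lipschitz, we get $\tilde b(q)<12$. Therefore $\{b'<10\}$ is a collar of depth $10$.

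It remains to check admissibility. On $\{b'\leq\kappa-1\}$ we have $|E|+|\nabla E|\leq Ce^{nb'}$ by \eqref{eq:regular}. On the rest of the collar $e^{\theta(b'-10)}\geq e^{\theta(\kappa-11)}$, and we use \eqref{eq:final}. Since $n>N>\theta$, we can choose $\kappa$ very negative, and then $\delta_n$ small, so that the collar is $\e_0$-admissible. This proves Theorem~\ref{thm:extend}, and with it Theorem~\ref{thm:main}. \qed

\end{document}
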